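\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,bm,enumerate,algorithm,algpseudocode}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{observation}{Observation}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\un}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\tr}{tr}

\title{Best Column Selection for Low-Rank Approximation:\\ Sharp Approximation Thresholds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Column subset selection (CSS) asks for the $k$ columns of a matrix whose span approximates the matrix best. In the Frobenius norm, volume sampling achieves the ratio $\sqrt{k+1}$, while the known hardness results only exclude ratios close to one. This paper closes the gap. We prove that, for every $\eps>0$ and every unitarily invariant norm, CSS is NP-hard to approximate within $(1-\eps)\sqrt{k+1}$. We next show that selecting columns by a Frobenius surrogate attains this threshold in every Schatten $p$-norm with $1\le p\le2$. For larger $p$ and for Ky Fan norms, the same rule has the best possible dependence on the number of columns. If $\alpha k$ columns may be used to compete with the best $k$ columns, we prove that the known Frobenius ratio $\sqrt{\alpha/(\alpha-1)}$ is optimal for every fixed rational $\alpha>1$, unless $\mathrm{NP}\subseteq\mathrm{BPP}$. Finally, our analysis extends to Nystr\"om and cross approximation, where the threshold is $k+1$.
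\end{abstract}

\section{Introduction}

The truncated singular value decomposition (SVD) is the standard way to compress a data matrix. Given $\bm A\in\R^{m\times n}$ with SVD $\bm A=\sum_j\sigma_j\bm u_j\bm v_j^\top$, the matrix
\[
\text{(Truncated SVD)}\qquad \bm A_k:=\sum_{j\in[k]}\sigma_j\bm u_j\bm v_j^\top
\]
is a best rank-$k$ approximation of $\bm A$ in every unitarily invariant norm. Its factors, however, mix all the columns of $\bm A$. When the columns are features, sensors, or sample points, one wants an approximation built from a few of them.

\subsection{Model Formulation of Column Subset Selection}

For $S\subseteq[n]$, let $\bm P_S$ be the orthogonal projector onto the span of the columns indexed by $S$. Given a unitarily invariant norm $\un{\cdot}$, we study
\begin{equation}\label{css}
\text{(CSS)}\qquad w^*:=\min_{S\subseteq[n]}\big\{\un{\bm A-\bm P_S\bm A}:|S|\le k\big\}.
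\end{equation}
An algorithm has \emph{ratio} $\beta$ if the objective value of its output is at most $\beta w^*$.

\medskip\noindent\textit{Model Interpretation.}
The usual guarantees for CSS compare the output with $\un{\bm A-\bm A_k}$, which is only a lower bound on $w^*$. In the Frobenius norm, this lower bound can be off by a factor arbitrarily close to $\sqrt{k+1}$ \cite{DRVW}. On such matrices every set of columns is poor, so they say nothing about how well one can compete with the \emph{best} set. The question we answer is whether CSS \eqref{css} admits a constant ratio, or any ratio substantially below $\sqrt{k+1}$, in polynomial time.

\subsection{Relevant Literature}

\textit{Algorithms for CSS.}
Deshpande, Rademacher, Vempala, and Wang \cite{DRVW} proved by volume sampling that some $k$ columns have Frobenius error at most $\sqrt{k+1}\,\|\bm A-\bm A_k\|_F$. Deshpande and Rademacher \cite{DR} found such columns in deterministic polynomial time, and Osinsky \cite{Os} did so with a single SVD; see also \cite{CK2}. With $r\ge k$ columns, Guruswami and Sinop \cite{GS} obtained the factor $\sqrt{(r+1)/(r+1-k)}$; see also \cite{BDM}. Better guarantees are known under assumptions on the spectrum \cite{DKM}. The greedy analysis in \cite{ABF} does compare with the best columns, but it measures the captured norm rather than the error, and it depends on the conditioning of the optimal set.

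\textit{Hardness of CSS.}
\c{C}ivril \cite{Civ} ruled out a polynomial-time approximation scheme in the Frobenius norm under the Unique Games Conjecture. Shitov \cite{Shi} proved that the exact problem is NP-complete. To the best of our knowledge, no hardness factor growing with $k$ was known for CSS \eqref{css}. Volume maximization is a different selection criterion with its own theory \cite{Nik,AV}. Its hardness does not transfer directly, since columns of small volume can still have a good span.

\textit{Submatrix Selection by a Frobenius Surrogate.}
Li and Xie \cite{LX} study the problem of selecting a submatrix of largest Ky Fan norm. They select by the Frobenius norm instead and lose only a Cauchy--Schwarz factor. They show that this loss is unavoidable for their rule by placing a flat spectrum next to a concentrated one. We use the surrogate idea for our upper bounds in Section~\ref{sec:norms}. A similar flat-versus-concentrated contrast appears in Section~\ref{sec:hard}: two vectors with the same sum can have Euclidean norms that differ by $\sqrt{k+1}$. To obtain a lower bound against all efficient algorithms, rather than against one rule, we make the flat vector reachable only by solving an NP-hard problem.

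\textit{Other Ingredients.}
Encoding label cover by linear equations goes back to \cite{ABSS}, and encoding exact cover by a sparse linear combination goes back to \cite{Nat}. The matrices that we use as backgrounds are variants of the lower-bound examples in \cite{DRVW,BDM,GS}.

\subsection{Summary of Main Contributions}

Our results are listed below and compared with the upper bounds in Table~\ref{tab}.
\begin{enumerate}[(i)]
\item In every unitarily invariant norm, it is NP-hard to decide whether the best $k$ columns are within $1+\eps$ of the truncated SVD or at least $(1-\eps)\sqrt{k+1}$ times worse (Theorem~\ref{thm:main}). This determines the approximability of Frobenius CSS, including the leading constant;
\item A Frobenius surrogate attains the same threshold for Schatten $p$-norms with $1\le p\le2$. For $p>2$ and for Ky Fan norms, it attains the optimal power of $n$ (Theorems~\ref{thm:alg} and~\ref{thm:far});
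\item The Guruswami--Sinop ratio is optimal at every constant oversampling rate, even against the best $k$ columns (Theorem~\ref{thm:over}); and
\item The ratio $k+1$ is asymptotically optimal for Nystr\"om and cross approximation (Corollary~\ref{cor:cross}).
\end{enumerate}

\begin{table}[h]
\centering
\caption{Summary of Approximation Ratios and Hardness Factors}\label{tab}
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{l|l|l|l}
\hline
Problem & Norm & Achievable ratio & Hardness (this paper)\\
\hline
CSS & Frobenius & $\sqrt{k+1}$ \cite{DR} & $(1-\eps)\sqrt{k+1}$\\
CSS & Schatten, $1\le p<2$ & $\sqrt{k+1}$ & $(1-\eps)\sqrt{k+1}$\\
CSS & Schatten, $2<p\le\infty$ & $\sqrt{k+1}\,n^{1/2-1/p}$ & $n^{1/2-1/p-\eps}$\\
CSS & Ky Fan $q$ & $1+k+k\sqrt n/q$ & $n^{1/2-\eps}/q$\\
CSS, $\alpha k$ columns & Frobenius & $\sqrt{\alpha/(\alpha-1)}$ \cite{GS} & $(1-\eps)\sqrt{\alpha/(\alpha-1)}$ $^{\dagger}$\\
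Nystr\"om & Nuclear & $k+1$ \cite{DR} & $(1-\eps)(k+1)$\\
Cross & Frobenius & $k+1$ \cite{ZO,CK1} & $(1-\eps)(k+1)$\\
\hline
\end{tabular}

\smallskip
{\footnotesize $^{\dagger}$ Unless $\mathrm{NP}\subseteq\mathrm{BPP}$. All other hardness factors hold unless $\mathrm P=\mathrm{NP}$.}
\end{table}

\noindent\textit{Organization.}
Section~\ref{sec:pre} collects preliminaries. Section~\ref{sec:hard} proves the main hardness result. Section~\ref{sec:norms} treats Schatten and Ky Fan norms, and Section~\ref{sec:over} treats oversampling. Section~\ref{sec:ext} covers Nystr\"om and cross approximation. Section~\ref{sec:con} concludes.

\medskip\noindent\textit{Notation.}
Vectors and matrices are bold, $[n]:=\{1,\dots,n\}$, and $\bm e_i$ is a coordinate vector. Submatrices are written $\bm A_{I,J}$, $\bm A_{I,:}$, and $\bm A_{:,J}$. We write $\|\cdot\|_2$ for the Euclidean and spectral norms, $\|\cdot\|_F$ for the Frobenius norm, $\|\cdot\|_*$ for the nuclear norm, $\|\cdot\|_{S_p}$ for the Schatten $p$-norm, and $\|\cdot\|_{(q)}$ for the sum of the $q$ largest singular values. The symbol $\un{\cdot}$ denotes a symmetric gauge function of the nonzero singular values, normalized so that $\un{\bm e_1\bm e_1^\top}=1$. Hence $\|\bm X\|_2\le\un{\bm X}\le\|\bm X\|_*$. In the hardness results, inputs are rational and encoded in binary.

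\section{Preliminaries}\label{sec:pre}

Our main instances have only $k+1$ rows. In that case CSS does not depend on the norm.

\begin{observation}\label{obs}
Suppose that $\bm A\in\R^{(k+1)\times n}$ has rank $k+1$. Then $w^*$ is the minimum of $\|\bm A^\top\bm y\|_2/\|\bm y\|_2$ over the nonzero vectors $\bm y$ that are orthogonal to $k$ linearly independent columns of $\bm A$.
\end{observation}

\begin{proof}
Enlarging the span multiplies the residual on the left by a projector, so we may assume that the span has dimension $k$. If $\bm y$ is its normal, the residual $\bm y\bm y^\top\bm A/\|\bm y\|_2^2$ has rank one. Its only nonzero singular value is $\|\bm A^\top\bm y\|_2/\|\bm y\|_2$.
\end{proof}

A \emph{label cover} instance consists of a bipartite graph, a label set $[L]$, and a map $\pi_{uv}:[L]\to[L]$ for each edge $uv$, where $u$ is on the left. A labeling satisfies $uv$ if $\pi_{uv}$ sends the label of $u$ to the label of $v$.

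\begin{lemma}[\cite{ALMSS,Raz}]\label{lem:lc}
For every $\delta>0$ there is an $L$ such that, for biregular label cover instances with label set $[L]$, it is NP-hard to distinguish the Yes case, where some labeling satisfies all edges, from the No case, where every labeling satisfies at most a $\delta$ fraction.
\end{lemma}

We may assume that both sides have the same size $N$. To arrange this, replace the vertices on each side by a suitable number of copies, and join all copies of adjacent vertices. Choosing one random copy of each vertex shows that the optimal value does not change. We let $\Delta$ denote the resulting degree.

\section{Hardness of CSS}\label{sec:hard}

We first describe the idea. Take the $d+1$ linear forms $\lambda_0,\dots,\lambda_d$ as columns, and choose coordinates in which the length of $\bm\lambda$ is essentially $|\sum_i\lambda_i|$. Normalize this sum to one. By Observation~\ref{obs}, any $d$ of these columns force $\bm\lambda$ to be a coordinate vector, with error about $1$. The flat vector would give error about $1/\sqrt{d+1}$. We add columns of negligible length that impose $\lambda_a=1/(d+1)$. Such a column is usable only when an auxiliary vector $\bm x$ solves an equation in the $a$th group of a hard linear system.

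\subsection{Groups of Affine Equations}

Fix $\eps\in(0,1/10)$ and an instance from Lemma~\ref{lem:lc} with $\delta=\eps$. Let $\rho:=\lceil L\Delta/\eps\rceil$ and $d:=\rho N$, so that $N\le\eps d$. Identify each $a\in[d]$ with a pair $(u,t)$, where $u$ is a left vertex and $t\in[\rho]$. If $v_1,\dots,v_\Delta$ are the neighbors of $u$, define
\[
\ell_{a,c}(\bm x):=\sum_{j\in[\Delta]}t^{j-1}\big(x_{v_j}-\pi_{uv_j}(c)\big),\qquad c\in[L],\ \bm x\in\R^N.
\]
We say that $\bm x$ \emph{solves group} $a$ if $\ell_{a,c}(\bm x)=0$ for some $c$.

\begin{lemma}\label{lem:groups}
In the Yes case, some $\bm x^*\in[L]^N$ solves all $d$ groups. In the No case, every $\bm x\in\R^N$ solves at most $2\eps d$ groups.
\end{lemma}

\begin{proof}
In the Yes case, let $\bm x^*$ list the right labels of a satisfying labeling.

In the No case, call $u$ \emph{consistent} if there is a $c$ with $x_{v_j}=\pi_{uv_j}(c)$ for all $j$. Give each consistent $u$ such a label $c$, and give $v$ the label $x_v$ whenever $x_v\in[L]$. This satisfies all edges at consistent vertices, so there are at most $\eps N$ of them. For any other $u$, each $\ell_{(u,t),c}(\bm x)$ is a nonzero polynomial in $t$ of degree less than $\Delta$. Thus at most $L\Delta\le\eps\rho$ groups of $u$ are solved. The total is at most $2\eps\rho N$.
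\end{proof}

\subsection{The Linear Forms and Their Vertices}

Set $k:=d+N$. Write $\bm z=(\lambda_0,\dots,\lambda_d,\bm x)\in\R^{k+1}$ and $s:=\sum_{i=0}^d\lambda_i$. Let $\ell_{a,c}(\bm x,s)$ denote $\ell_{a,c}$ with its constant term multiplied by $s$.

Let $H\ge L$ be an integer bound on the absolute values of all coefficients of the $\ell_{a,c}$. Then $D:=((k+1)H)^{k+1}$ bounds every determinant of order at most $k+1$ with entries in $[-H,H]$. Put $R:=\lceil4(d+1)^2D/\eps\rceil$. We use three families of linear forms in $\bm z$:
\begin{align*}
\text{(Background)}\quad&\lambda_i, &&0\le i\le d,\\
\text{(Pinning)}\quad&x_v-cs, &&v\in[N],\ c\in[L],\\
\text{(Linking)}\quad&\lambda_a-\frac{s}{d+1}-R^{a}\,\ell_{a,c}(\bm x,s), &&a\in[d],\ c\in[L].
\end{align*}
A \emph{vertex} is a nonzero $\bm z$ at which $k$ linearly independent forms of this list vanish.

The factors $R^a$ put the groups on different scales. Without them, two linking forms with a common zero could spread the mass of $\bm\lambda$ over two coordinates. The next lemma shows that this cannot happen.

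\begin{lemma}\label{lem:vertex}
In the No case, every vertex satisfies $\|\bm\lambda\|_2\ge(1-3\eps)|s|$.
\end{lemma}

\begin{proof}
We may assume that $s=1$ and $\|\bm\lambda\|_2\le1$. Put $y_i:=\lambda_i-1/(d+1)$, so that $|y_i|\le2$. Fix $k$ independent forms that vanish at the vertex. Let $Z$, $\mathcal P$, and $\mathcal L$ index the background, pinning, and linking forms among them. The vertex is their only common zero with $s=1$. We proceed in three steps.

\medskip\noindent\textbf{Few Groups Are Used.}
We claim that the affine equations
\begin{equation}\label{eq:sys}
\ell_{a,c}=0\quad\text{for }(a,c)\in\mathcal L,\qquad x_v=c\quad\text{for }(v,c)\in\mathcal P
\end{equation}
have a common solution $\bm x^\circ$. At the vertex we have $\ell_{a,c}(\bm x)=y_a/R^a$, so each equation is violated by at most $2/R$. Suppose that \eqref{eq:sys} is inconsistent. A minimal inconsistent subsystem has at most $N+1$ equations. By Cramer's rule, a combination of them with integer coefficients of absolute value at most $D$ is a nonzero integer constant. Evaluating it at $\bm x$ gives $1\le2(N+1)D/R$, a contradiction.

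By Lemma~\ref{lem:groups}, the set $\Gamma$ of groups that occur in $\mathcal L$ therefore has $|\Gamma|\le2\eps d$.

\medskip\noindent\textbf{The Scales Separate the Coordinates.}
Let $\bm h_{a,c}$ be the linear part of $\ell_{a,c}$. Let $U_0\subseteq\R^{d+1}$ consist of the vectors $\bm\omega=(\omega_0,\dots,\omega_d)$ for which some $\bm\xi\in\R^N$ satisfies
\begin{equation}\label{eq:hom}
\omega_a=\bm h_{a,c}^\top\bm\xi\quad\text{for }(a,c)\in\mathcal L,\qquad \xi_v=0\quad\text{for }(v,c)\in\mathcal P.
\end{equation}
Define $U:=\{(R^i\omega_i)_{i=0}^d:\bm\omega\in U_0\}$. Substitute $\bm x=\bm x^\circ+\bm\xi$. A vector $\bm\lambda'$ with sum one then extends to a common zero of the forms in $\mathcal P$ and $\mathcal L$ if and only if $\bm\lambda'-\bm 1/(d+1)\in U$. In particular, $\bm y\in U$.

Scan the indices $i=d,d-1,\dots,0$. Put $i$ into a set $B$ if, as a function on $U_0$, the coordinate $\omega_i$ is not a linear combination of the coordinates already in $B$. Then $|B|=\dim U_0=\dim U$. Every $i\notin\Gamma$ lies in $B$, because $\bm e_i\in U_0$. For $a\notin B$, there are coefficients $\kappa_b$ with
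\[
\omega_a=\sum_{b\in B,\ b>a}\kappa_b\,\omega_b\qquad\text{for all }\bm\omega\in U_0.
\]
To bound them, choose a basis of the row space of \eqref{eq:hom} from among its rows, and append the vectors $\bm e_b$ for $b\in B$ with $b>a$. These integer vectors are linearly independent, and the $\kappa_b$ occur in the expansion of $\bm e_a$ in them. Cramer's rule gives $|\kappa_b|\le D$. Since $\bm y\in U$, it follows that
\begin{equation}\label{eq:flat}
|y_a|\le\sum_{b\in B,\ b>a}|\kappa_b|\,R^{a-b}|y_b|\le\frac{2dD}{R}\le\frac{\eps}{d+1}\qquad\text{for all }a\notin B.
\end{equation}

\medskip\noindent\textbf{One Coordinate Carries the Remaining Mass.}
By \eqref{eq:flat}, we have $\lambda_a>0$ for $a\notin B$, and hence $Z\subseteq B$. Because the vertex is unique, $\bm y$ is the only point of $U$ that satisfies the $|Z|+1$ equations $\sum_iy_i=0$ and $y_i=-1/(d+1)$ for $i\in Z$. Therefore $|B|=\dim U\le|Z|+1$, and at most one index of $B$ has $\lambda_i\neq0$. The indices outside $B$ lie in $\Gamma$, so their total mass is at most $2\eps d\,(1+\eps)/(d+1)\le3\eps$. Since $s=1$, one coordinate of $\bm\lambda$ is at least $1-3\eps$.
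\end{proof}

\subsection{The Approximation Threshold}

It remains to turn the forms into columns.

\begin{theorem}\label{thm:main}
For every $\eps>0$, given $\bm A\in\Q^{(k+1)\times n}$ of rank $k+1$, it is NP-hard to distinguish
\[
\text{\rm(Yes)}\quad w^*\le(1+\eps)\,\sigma_{k+1}(\bm A)\qquad\text{from}\qquad\text{\rm(No)}\quad w^*\ge(1-\eps)\sqrt{k+1}\,\sigma_{k+1}(\bm A).
\]
Consequently, for every unitarily invariant norm and every $\eps>0$, no polynomial-time algorithm for CSS \eqref{css} has ratio $(1-\eps)\sqrt{k+1}$ unless $\mathrm P=\mathrm{NP}$.
\end{theorem}

\begin{proof}
It suffices to prove the two bounds with $O(\eps)$ in place of $\eps$.

\medskip\noindent\textbf{Constructing the Matrix.}
Multiply the pinning and linking forms by a rational $\eta\in(0,1]$. Let $Q(\bm z)$ be the sum of the squares of all forms after this scaling, so that $Q(\bm z)\ge\|\bm\lambda\|_2^2$. Choose $\eta$ small enough that
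\begin{equation}\label{eq:eta}
Q(\bm z)\le\frac{1+\eps}{d+1}\qquad\text{whenever }\bm\lambda=\frac{\bm 1}{d+1}\text{ and }\bm x\in[L]^N.
\end{equation}
At these points, each unscaled pinning or linking form has absolute value at most $R^dH(NL+1)$. Hence $\eta$ can be chosen with polynomially many bits.

From $x_v=(x_v-s)+s$ and $s^2\le(d+1)\|\bm\lambda\|_2^2$, we get $\|\bm z\|_2^2\le3N(d+1)\eta^{-2}Q(\bm z)$. Choose a rational $\mu>0$, again with polynomially many bits, such that $\mu^2\le\eps\eta^2/(3N(d+1))$. The invertible map $\bm T\bm z:=(s,\mu\lambda_1,\dots,\mu\lambda_d,\mu\bm x)$ then satisfies
\begin{equation}\label{eq:T}
s^2\le\|\bm T\bm z\|_2^2\le s^2+\eps Q(\bm z).
\end{equation}
For each scaled form $g$, give $\bm A$ the column $\bm a$ defined by $\bm a^\top\bm T\bm z=g(\bm z)$ for all $\bm z$. Then $\|\bm A^\top\bm T\bm z\|_2^2=Q(\bm z)$, and $\bm A$ has rank $k+1$. The numbers $H$, $D$, and $R^d$ have polynomially many bits, so $\bm A$ is computed in polynomial time.

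The minimum of $Q(\bm z)/\|\bm T\bm z\|_2^2$ over all nonzero $\bm z$ is $\sigma_{k+1}^2$. By Observation~\ref{obs}, its minimum over the vertices is $(w^*)^2$. Using $s^2\le(d+1)Q(\bm z)$ together with \eqref{eq:eta} and \eqref{eq:T}, we obtain
\begin{equation}\label{eq:sigma}
\frac1{d+1+\eps}\le\sigma_{k+1}^2\le\frac{1+\eps}{d+1}.
\end{equation}

\medskip\noindent\textbf{The Yes Case.}
Take $\bm x^*$ from Lemma~\ref{lem:groups}. Select the $N$ pinning forms $x_v-x_v^*s$. For each group $a$, also select one linking form with $\ell_{a,c}(\bm x^*)=0$. The common zeros of these $k$ forms are exactly the multiples of $(\bm 1/(d+1),\bm x^*)$, so this point is a vertex. By \eqref{eq:eta} and \eqref{eq:T}, we have $(w^*)^2\le(1+\eps)/(d+1)$. By \eqref{eq:sigma}, this is $(1+O(\eps))\sigma_{k+1}^2$.

\medskip\noindent\textbf{The No Case.}
Lemma~\ref{lem:vertex} gives $s^2\le(1-3\eps)^{-2}Q(\bm z)$ at every vertex. By \eqref{eq:T},
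\[
(w^*)^2\ge\frac1{(1-3\eps)^{-2}+\eps}=1-O(\eps).
\]
Since $k+1\le(1+\eps)(d+1)$, inequality \eqref{eq:sigma} gives $(w^*)^2\ge(1-O(\eps))(k+1)\sigma_{k+1}^2$.
\end{proof}

We make two remarks about Theorem~\ref{thm:main}: (i) together with \cite{DR}, it shows that the best polynomial-time ratio in the Frobenius norm is $\sqrt{k+1}$ up to a factor $1-o(1)$, unless $\mathrm P=\mathrm{NP}$; and (ii) the hardness persists under the promise that some $k$ columns are almost as good as the truncated SVD.

\section{Schatten and Ky Fan Norms}\label{sec:norms}

Theorem~\ref{thm:main} holds in every norm, but volume sampling is analyzed in the Frobenius norm. To obtain upper bounds in other norms, we follow the approach of \cite{LX} and select by a Frobenius criterion. We apply the criterion to a reweighted matrix, using the following result.

\begin{lemma}[\cite{Os}; see also \cite{CK2}]\label{lem:os}
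Let $\widehat{\bm A}\in\R^{m\times n}$, and let $\bm V\in\R^{n\times k}$ have orthonormal columns. With polynomially many arithmetic operations, one can deterministically find a set $S$ of size $k$ such that $\bm V_{S,:}$ is invertible and
\[
\|\widehat{\bm A}-\widehat{\bm A}_{:,S}\bm V_{S,:}^{-\top}\bm V^\top\|_F^2\le(k+1)\,\|\widehat{\bm A}-\widehat{\bm A}\bm V\bm V^\top\|_F^2.
\]
\end{lemma}

\begin{algorithm}[h]
\caption{Selection Algorithm for CSS \eqref{css}}\label{alg}
\begin{algorithmic}[1]
\State \textbf{Input:} A matrix $\bm A$, an integer $k<\operatorname{rank}\bm A$, and an exponent $\gamma>0$
\State Compute the SVD of $\bm A$ and set $\bm V:=[\bm v_1,\dots,\bm v_k]$
\State Form the surrogate $\widehat{\bm A}:=\sum_{j>k}\sigma_j^{\gamma}\bm u_j\bm v_j^\top$
\State \textbf{Output:} The set $S$ given by Lemma~\ref{lem:os} for $(\widehat{\bm A},\bm V)$
\end{algorithmic}
\end{algorithm}

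As in \cite{Os}, we count exact arithmetic operations and one SVD. If $k\ge\operatorname{rank}\bm A$, then any column basis has zero error.

\begin{theorem}\label{thm:alg}
Algorithm~\ref{alg} has the following ratios for CSS \eqref{css}:
\begin{enumerate}[(i)]
\item $\sqrt{k+1}$ in the Schatten $p$-norm with $1\le p\le2$, using $\gamma=p/2$;
\item $\sqrt{k+1}\,n^{1/2-1/p}$ in the Schatten $p$-norm with $2<p\le\infty$, using $\gamma=1$; and
\item $1+k+k\sqrt n/q$ in the Ky Fan $q$-norm, using $\gamma=1$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $\bm F:=\bm A-\bm A_k$ and $\bm Z:=\bm I-\bm I_{:,S}\bm V_{S,:}^{-\top}\bm V^\top$. Since $\bm V^\top\bm Z=\bm 0$, we have $\bm A\bm Z=\bm F\bm Z$. Also $(\bm I-\bm P_S)\bm A=(\bm I-\bm P_S)\bm A\bm Z$. Thus the objective value of $S$ is at most $\un{\bm F\bm Z}$, while $w^*\ge\un{\bm F}$. Lemma~\ref{lem:os} gives
\begin{equation}\label{eq:sur}
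\sum_{j>k}\sigma_j^{2\gamma}\,\|\bm Z^\top\bm v_j\|_2^2\le(k+1)\sum_{j>k}\sigma_j^{2\gamma}.
\end{equation}

For Part (i), the function $x\mapsto x^{p/2}$ is concave. Apply Jensen's inequality to the diagonal of $\bm F\bm Z\bm Z^\top\bm F^\top$ in the basis $\{\bm u_j\}$, and then to \eqref{eq:sur}. This yields
\[
\|\bm F\bm Z\|_{S_p}^p\le\sum_{j>k}\sigma_j^p\,\|\bm Z^\top\bm v_j\|_2^p\le(k+1)^{p/2}\sum_{j>k}\sigma_j^p.
\]

For Part (ii), we have
\[
\|\bm F\bm Z\|_{S_p}\le\|\bm F\bm Z\|_F\le\sqrt{k+1}\,\|\bm F\|_F\le\sqrt{k+1}\,n^{1/2-1/p}\|\bm F\|_{S_p}.
\]

For Part (iii), the rows of $\bm C:=\bm F-\bm F\bm Z$ lie in the column span of $\bm V$, which is orthogonal to the rows of $\bm F$. Hence $\operatorname{rank}\bm C\le k$, and \eqref{eq:sur} gives $\|\bm C\|_F^2\le k\|\bm F\|_F^2$. Therefore $\|\bm C\|_{(q)}\le\sqrt k\,\|\bm C\|_F\le k\|\bm F\|_F$. Separating the $q$ largest singular values of $\bm F$ from the rest gives $\|\bm F\|_F\le(1+\sqrt n/q)\|\bm F\|_{(q)}$. The triangle inequality completes the proof.
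\end{proof}

Part (i) is tight by Theorem~\ref{thm:main}. The powers of $n$ in Parts (ii) and (iii) are the price of changing the norm. The next result shows that every efficient algorithm must pay it.

\begin{theorem}\label{thm:far}
For every $\eps>0$ and every unitarily invariant norm, CSS \eqref{css} is NP-hard to approximate within $n^{1/2-\eps}/\un{\bm I_n}$, even when $k\le n^{\eps}$.
\end{theorem}

\begin{proof}
We reduce from exact cover by 3-sets. Given $h$ triples in $[3k]$, it is NP-hard to decide whether $k$ of them cover $[3k]$. Let $\bm C\in\{0,1\}^{3k\times h}$ be the incidence matrix. Set $M:=(h+k)^{\lceil1/\eps\rceil}$, $n:=M+h$, and
\[
\bm A:=\begin{pmatrix}\bm C/(2h)&\bm 1_{3k}\bm 1_M^\top\\ \bm 0&\bm I_M\end{pmatrix}.
\]
If a cover exists, its columns span $(\bm 1_{3k},\bm 0)$. Hence $w^*\le\un{\bm I_M}+\|\bm C\|_*/(2h)\le2\un{\bm I_n}$.

Otherwise, for any $k$ selected columns, some element $i$ lies in no selected triple. Let $\bm\omega$ be the unit vector with equal positive entries on $M-k$ unselected columns of the second block. Take any combination of the selected columns, and let $c_j$ be its coefficients on those in the second block. Consider row $i$ and the identity rows of the selected columns. The squared distance from $\bm A\bm\omega$ to this combination is at least
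\[
\Big(\sqrt{M-k}-\sum_jc_j\Big)^2+\sum_jc_j^2\ge\frac{M-k}{k+1}
\]
by the Cauchy--Schwarz inequality. Thus $w^*\ge\sqrt{(M-k)/(k+1)}$. Since $k+1\le n^\eps$, this exceeds $2n^{1/2-\eps}$ for all large instances.
\end{proof}

\section{Hardness of CSS with Oversampling}\label{sec:over}

We now fix a rational $\alpha>1$ and let the algorithm use $\alpha k$ columns. The result of \cite{GS} then gives squared Frobenius error at most $\frac{\alpha}{\alpha-1}(w^*)^2$. The instances of Section~\ref{sec:hard} do not apply, since one extra column reduces their error to zero.

We first need a background matrix of constant size on which the bound of \cite{GS} is nearly attained. Let
\[
f(t):=\frac{\alpha^2-t}{(\alpha-1)^2}
\]
be the tangent line at $t=\alpha$ to the function $t/(t-1)$, which is convex for $t>1$.

\begin{lemma}\label{lem:bg}
For every $\eps>0$, there are integers $b,M$ and a matrix $\bm W\in\Q^{b\times M}$ such that $\bm B:=\binom{\bm W}{\bm I_M}$ satisfies
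\[
\|\bm B-\bm P_S\bm B\|_F^2\ge M\big(f(|S|/b)-\eps\big)\qquad\text{for all }S\subseteq[M].
\]
\end{lemma}

\begin{proof}
See Appendix~\ref{app}.
\end{proof}

In contrast, projecting $\bm B$ onto its first $b$ coordinates leaves squared error $M$. We again make these good directions available only through a hard problem.

\begin{theorem}\label{thm:over}
For every rational $\alpha>1$ and every $\eps>0$, there is a randomized polynomial-time reduction from an NP-hard problem to triples $(\bm A,k,\tau)$ with the following properties:
\begin{enumerate}[(i)]
\item in the Yes case, some $k$ columns have $\|\bm A-\bm P_S\bm A\|_F^2\le(1+\eps)\tau$; and
\item in the No case, with probability at least $2/3$, every set $S$ of at most $\alpha k$ columns has $\|\bm A-\bm P_S\bm A\|_F^2\ge(1-\eps)\frac{\alpha}{\alpha-1}\tau$.
\end{enumerate}
\end{theorem}

\begin{proof}
Assume that $\eps<1$. It suffices to prove the bounds with $O_\alpha(\eps)$ in place of $\eps$. Fix the matrix $\bm B$ of Lemma~\ref{lem:bg}, and put $\rho:=\lceil1/\eps\rceil$ and $C:=2\alpha b\rho$. Take an instance from Lemma~\ref{lem:lc} with $\delta=\eps^2/(4C)$.

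\medskip\noindent\textbf{Constructing the Matrix.}
There are $G:=\rho N$ groups $g=(u,t)$, where $u$ is a left vertex and $t\in[\rho]$. Each group owns $b+M$ rows. Let $\bm e_{g,1},\dots,\bm e_{g,b}$ be the coordinate vectors of its first $b$ rows. There is also one auxiliary row for each \emph{atom} $(v,c)$, where $v$ is a right vertex and $c\in[L]$. The \emph{atoms of} $(u,c)$ are the pairs $(v,\pi_{uv}(c))$ over the neighbors $v$ of $u$. The columns are of three kinds.
\begin{enumerate}[(a)]
\item Each group has a copy of $\bm B$ in its own rows. These are the background columns.
\item Each atom has a column supported on its row.
\item Each group $g=(u,t)$, index $i\in[b]$, and label $c\in[L]$ have a linking column $\bm e_{g,i}+R\bm h_{g,i,c}$. The vector $\bm h_{g,i,c}$ is supported on the atoms of $(u,c)$.
\end{enumerate}
Let $\bm H$ be the matrix formed by the atom columns and the vectors $\bm h_{g,i,c}$, and let $\nu$ be its total number of rows and columns. Choose its nonzero entries independently and uniformly from $[\Lambda]$, where $\Lambda:=3\nu2^\nu$. By the Schwartz--Zippel lemma and a union bound, with probability at least $2/3$, every square submatrix of $\bm H$ whose support contains a perfect matching is nonsingular. In the No case we assume that this event holds.

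Set
\[
k:=bG+N,\qquad \tau:=GM,\qquad D:=(\Lambda NL)^{NL},\qquad R:=\lceil\alpha kD/\eps\rceil.
\]
Finally, scale the columns in (b) and (c) so that their total squared norm is at most $\eps$. Scaling changes no span, so we ignore it below. All entries have polynomially many bits. Note that $k\le(1+\eps)bG$ and $\alpha k\le CN$.

\medskip\noindent\textbf{The Yes Case.}
Take a satisfying labeling. Select the $N$ atom columns of its right labels and the $bG$ linking columns of its left labels. Their span contains every $\bm e_{g,i}$. The squared error is therefore at most $GM+\eps\le(1+\eps)\tau$.

\medskip\noindent\textbf{The No Case: Few Groups Are Exposed.}
Fix a set $S$ with $|S|\le\alpha k$. Let $\mathcal H$ be the family of columns of $\bm H$ that belong to the selected atom and linking columns. Let $K$ be the set of atoms whose coordinate vectors lie in the span of $\mathcal H$. Then $|K|\le CN$. Call a left vertex $u$, and each of its groups, \emph{exposed} if $K$ contains all the atoms of $(u,c)$ for some $c$.

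We claim that at most an $\eps$ fraction of the left vertices are exposed. Suppose otherwise. At most an $\eps/2$ fraction of the right vertices have more than $2C/\eps$ atoms in $K$. By regularity, more than an $\eps/2$ fraction of the edges join an exposed vertex to one of the other right vertices. Give each exposed vertex its label $c$, and give each right vertex a random label from its atoms in $K$, if it has any. The expected fraction of satisfied edges exceeds $(\eps/2)\cdot\eps/(2C)=\delta$, a contradiction.

\medskip\noindent\textbf{The No Case: Linking Columns Do Not Help the Other Groups.}
Consider a minimal linearly dependent subfamily $\mathcal C$ of $\mathcal H$. By our assumption on $\bm H$, its members cannot be matched to distinct atoms in their supports. By Hall's theorem, some subfamily of $\mathcal C$ is supported on fewer atoms than it has members. That subfamily is dependent, so it equals $\mathcal C$. Since $\mathcal C$ has rank $|\mathcal C|-1$, it spans the coordinate vectors of all atoms in its support. These atoms therefore belong to $K$.

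It follows that, for a selected linking column of an unexposed group, the vector $\bm h_{g,i,c}$ is outside the span of the other members of $\mathcal H$. Its squared distance from that span is a ratio of two positive integer Gram determinants, with denominator at most $D^2$. Thus the distance is at least $1/D$.

Let $\bm\Pi$ be the projector onto the rows of the unexposed groups. Let $\bm q$ be any combination of the selected atom and linking columns, and let $\bm q'$ be its part in the auxiliary rows. Each coefficient on a linking column of an unexposed group has absolute value at most $D\|\bm q'\|_2/R$. Hence $\|\bm\Pi\bm q\|_2\le\eps\|\bm q'\|_2$. For every vector $\bm r$ that vanishes on the auxiliary rows, the triangle and Cauchy--Schwarz inequalities now give
\[
\|\bm r-\bm q\|_2^2\ge\|\bm\Pi\bm r-\bm\Pi\bm q\|_2^2+\|\bm q'\|_2^2\ge\frac{\|\bm\Pi\bm r\|_2^2}{1+\eps^2}.
\]
We apply this with $\bm r$ equal to a background column minus a combination of selected background columns. Let $t_gb$ be the number of selected background columns in group $g$. By Lemma~\ref{lem:bg},
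\[
(1+\eps^2)\,\|\bm A-\bm P_S\bm A\|_F^2\ge M\sum_{g\text{ unexposed}}\big(f(t_g)-\eps\big)\ge M\Big(\sum_gf(t_g)-\eps Gf(0)-\eps G\Big).
\]
The function $f$ is affine and decreasing, and $\sum_gt_g\le\alpha(1+\eps)G$. The right-hand side is therefore at least $\tau\,(f(\alpha)-O_\alpha(\eps))$, where $f(\alpha)=\alpha/(\alpha-1)$.
\end{proof}

Thus, unless $\mathrm{NP}\subseteq\mathrm{BPP}$, comparing with the best $k$ columns instead of the truncated SVD improves the ratio of \cite{GS} at no constant oversampling rate.

\section{Extensions to Nystr\"om and Cross Approximation}\label{sec:ext}

Cross approximation selects both rows and columns of a possibly nonsymmetric matrix $\bm G$:
\[
\text{(Cross)}\qquad\min_{|I|=|J|=k}\big\{\un{\bm G-\bm G_{:,J}\bm G_{I,J}^{-1}\bm G_{I,:}}:\bm G_{I,J}\text{ is nonsingular}\big\}.
\]
Nystr\"om approximation is the version with $\bm G\succeq0$ and $I=J$. For cross approximation in the Frobenius norm, the ratio $k+1$ was shown to exist in \cite{ZO} and achieved in polynomial time in \cite{CK1}. For Nystr\"om approximation in the nuclear norm, it follows by applying \cite{DR} to $\bm G^{1/2}$.

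\begin{corollary}\label{cor:cross}
For every $\eps>0$ and every unitarily invariant norm, Nystr\"om and cross approximation are NP-hard to approximate within $(1-\eps)(k+1)$.
\end{corollary}

\begin{proof}
Let $\bm G:=\bm A^\top\bm A$ with $\bm A$ from Theorem~\ref{thm:main}. Suppose that $\bm G_{I,J}$ is nonsingular, and let $\bm y_I,\bm y_J$ be unit normals to the spans of $\bm A_{:,I}$ and $\bm A_{:,J}$. The matrix $\bm I-\bm A_{:,J}\bm G_{I,J}^{-1}\bm A_{:,I}^\top$ annihilates the columns of $\bm A_{:,J}$ and fixes $\bm y_I$. It therefore equals $\bm y_I\bm y_J^\top/(\bm y_J^\top\bm y_I)$. Hence the residual has rank one, and its norm is
\[
\frac{\|\bm A^\top\bm y_I\|_2\,\|\bm A^\top\bm y_J\|_2}{|\bm y_J^\top\bm y_I|}\ge(w^*)^2.
\]
Equality holds when $I=J$ is an optimal independent set for CSS. Both problems thus have optimal value $(w^*)^2$, and Theorem~\ref{thm:main} applies.
\end{proof}

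\section{Conclusions}\label{sec:con}

We have determined the approximation threshold of Frobenius CSS, with exactly $k$ columns and at every constant oversampling rate. In both settings the bounds from volume sampling are optimal. Three questions remain. Our instances for Theorems~\ref{thm:main} and~\ref{thm:over} have entries of exponentially different magnitudes, and we do not know whether the same thresholds hold for polynomially conditioned matrices. The reduction in Theorem~\ref{thm:over} is randomized. For Schatten norms with $p>2$ and for Ky Fan norms, we have determined the power of $n$ but not the joint dependence on $n$ and $k$.

\appendix
\section{Proof of Lemma~\ref{lem:bg}}\label{app}

Fix a small $\theta>0$, let $b$ be large, and put $M:=\lceil\theta^{-2}\rceil b$. Let $\bm W$ have independent standard Gaussian entries and columns $\bm w_1,\dots,\bm w_M$. Since $f(t)\le0$ for $t\ge\alpha^2$, it suffices to consider sets $S$ with $t:=|S|/b\le\alpha^2$. Write
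\[
\bm K:=\sum_{j\in S}\bm w_j\bm w_j^\top,\qquad F_S:=\tr(\theta b\bm I+\bm K)^{-1}.
\]

\noindent\textbf{Bounding the Error by $F_S$.}
For $j\notin S$, the squared distance from the $j$th column of $\bm B$ to the selected span is
\[
1+\min_{\bm c}\big\{\|\bm w_j-\bm W_{:,S}\bm c\|_2^2+\|\bm c\|_2^2\big\}=1+\bm w_j^\top(\bm I+\bm K)^{-1}\bm w_j.
\]
Sum over $j\notin S$, and use $\tr((\bm I+\bm K)^{-1}\bm K)\le b$ and $\theta b\ge1$. This gives
\begin{equation}\label{eq:err}
\|\bm B-\bm P_S\bm B\|_F^2\ge M-(\alpha^2+1)b+\lambda_{\min}(\bm W\bm W^\top)\,F_S.
\end{equation}
With probability at least $1-e^{-b/2}$, the smallest singular value of $\bm W$ is at least $\sqrt M-2\sqrt b$ \cite{DS}. In that case $\lambda_{\min}(\bm W\bm W^\top)\ge(1-4\theta)M$.

\medskip\noindent\textbf{The Mean of $F_S$.}
For $j\in S$, let $\bm K_j:=\bm K-\bm w_j\bm w_j^\top$ and $\zeta_j:=\bm w_j^\top(\theta b\bm I+\bm K_j)^{-1}\bm w_j$. Taking the trace of $(\theta b\bm I+\bm K)^{-1}(\theta b\bm I+\bm K)$ and applying the Sherman--Morrison formula gives
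\[
b=\theta bF_S+\sum_{j\in S}\frac{\zeta_j}{1+\zeta_j}.
\]
By independence and eigenvalue interlacing,
\[
\E\zeta_j=\E\tr(\theta b\bm I+\bm K_j)^{-1}\le\phi:=\E F_S+\frac1{\theta b}.
\]
Jensen's inequality then gives $1\le\theta\phi+t\phi/(1+\phi)$. Equivalently, $1/\phi\le t-1+\theta(1+\phi)$.

If $\phi\le f(0)$, put $t':=t+\theta(1+f(0))$. Then $t'>1$ and $\phi\ge1/(t'-1)\ge f(t')-1$. If $\phi>f(0)$, then $\phi>f(t)$. In both cases, $\E F_S\ge f(t)-1-O_\alpha(\theta)$ for large $b$.

\medskip\noindent\textbf{A Bound for All Sets $S$.}
The gradient of $F_S$ with respect to $\bm W_{:,S}$ is $-2(\theta b\bm I+\bm K)^{-2}\bm W_{:,S}$. Its squared Frobenius norm is at most $4b/(\theta b)^3$. Gaussian concentration therefore gives
\[
\Pr[F_S<\E F_S-\theta]\le\exp(-\theta^5b^2/8).
\]
There are only $2^M=2^{O_\theta(b)}$ sets $S$. Thus, for large $b$, some $\bm W$ satisfies the eigenvalue bound and $F_S\ge f(t)-1-O_\alpha(\theta)$ for all relevant $S$. For this $\bm W$, inequality \eqref{eq:err} yields
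\[
\|\bm B-\bm P_S\bm B\|_F^2\ge M\big(f(t)-O_\alpha(\theta)\big).
\]
Choose $\theta$ so that the last error term is less than $\eps$. The columns of $\bm B$ are always linearly independent, so the left-hand side is continuous in $\bm W$. A small perturbation therefore makes $\bm W$ rational. \qed

\end{document}
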